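\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\dD}{{\mathcal D}}
\newcommand{\gG}{{\mathcal G}}
\newcommand{\hH}{{\mathcal H}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\core}{core}

\begin{document}
\title[The linkedness of convex polytopes]
{On the linkedness of graphs of convex polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A graph is $k$-linked if any $k$ disjoint pairs of its nodes can be
joined by $k$ disjoint paths. For every $d$, the largest integer $k$
such that the graph of every $d$-dimensional convex polytope is
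$k$-linked is shown to be $\lfloor (2d+3)/5 \rfloor$. This settles a
problem which goes back to Larman and Mani (1970) and shows that
Gallivan's examples are optimal. More generally, any
$\lfloor (4d+7)/5 \rfloor$ vertices of a $d$-dimensional polytope are
shown to be the roots of a complete minor of its graph, and this bound
is sharp as well. The same conclusion holds for every affinely
independent set of vertices.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

A basic problem in the combinatorics of convex polytopes is to find
out how well connected their graphs must be. By Balinski's theorem
\cite{Ba}, the graph $\gG(P)$ formed by the vertices and edges of a
$d$-dimensional polytope $P$ is $d$-connected. Athanasiadis \cite{At}
obtained the sharp analogue of this result for the graphs formed by
faces of higher dimension. Through Menger's theorem, such statements
provide disjoint paths between two sets of nodes, but they give no
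control over which node is joined to which. In this paper we determine
how many disjoint paths in $\gG(P)$ can be guaranteed when both ends
of each path are prescribed.

A graph is called \emph{$k$-linked} if it has at least $2k$ nodes and,
for all distinct nodes $s_1,\dots,s_k, t_1,\dots,t_k$, it contains $k$
pairwise disjoint paths, the $i$th of which joins $s_i$ to $t_i$. The
study of this property for graphs of polytopes was begun by Larman and
Mani \cite{LM} in 1970. We prove the following theorem.

\begin{theorem}
For $d \ge 1$, let $k(d)$ be the maximum of the integers $k$ for which
every $d$-dimensional convex polytope has a $k$-linked graph. Then
\[ k(d) \, = \, \left\lfloor \frac{2d+3}{5} \right\rfloor. \]
\label{thm:link}
\end{theorem}

Let us compare this with what was known. Larman and Mani proved that
$k(d) \ge \lfloor (d+1)/3 \rfloor$ and asked whether all
$d$-dimensional polytopes have $\lfloor d/2 \rfloor$-linked graphs;
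see also \cite[Problem 20.2.6]{Ka}. Gallivan \cite{Ga} gave a negative
answer, with examples showing that
$k(d) \le \lfloor (2d+3)/5 \rfloor$. Werner and Wotzlaw \cite{WW}
raised the lower bound to $\lfloor (d+2)/3 \rfloor$ and determined the
minimum linkedness of polytopes with at most $(6d+7)/5$ vertices.
These upper and lower bounds agree only for $d \le 5$ and
$d = 7, 8, 10, 13$, and the first open value, $k(6)$, is the subject
of \cite[Problem 1]{WW}. Sharp results were also available for two
special classes: simplicial polytopes \cite{LM} and, for $d \ne 3$,
cubical polytopes \cite{BPU1, BPU2} have
$\lfloor (d+1)/2 \rfloor$-linked graphs. A recent account of the
subject is \cite[Chapter 4]{PV}. Theorem \ref{thm:link} gives
$k(6)=3$ and shows that the answer to the question of Larman and Mani
is positive exactly when $d \le 7$, $d=9$ or $d=11$.

We will deduce Theorem \ref{thm:link} from a stronger statement. A set
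$T$ of nodes of a graph is said to \emph{root a complete minor} if
there are pairwise disjoint connected subgraphs, one containing each
element of $T$, any two of which are joined by an edge. If this holds,
then any disjoint pairs of elements of $T$ can be joined by disjoint
paths.

\begin{theorem}
Let $T$ be a set of vertices of a $d$-dimensional convex polytope $P$.
Then $T$ roots a complete minor in $\gG(P)$ in each of the following
cases:
\begin{itemize}
\itemsep=0pt
\item[{\rm (i)}] $T$ is affinely independent,
\item[{\rm (ii)}] $|T| \le \lfloor (4d+7)/5 \rfloor$.
\end{itemize}
The bound in {\rm (ii)} is best possible for every $d \ge 2$.
\label{thm:minor}
\end{theorem}

Gr\"unbaum \cite{Gr} showed that $\gG(P)$ contains a subdivision of
the complete graph $K_{d+1}$, and the lower bounds for $k(d)$ in
\cite{LM, WW} come from combining this fact with Balinski's theorem.
For $d \ge 4$ one cannot in general prescribe even three of the branch
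vertices of such a subdivision \cite{GLM}. Part (i) says that, for
minors, one can prescribe a whole affine basis. For $d=3$ it follows
from the theorem of Fabila-Monroy and Wood \cite{FW} on rooted
$K_4$-minors of 3-connected planar graphs. Since the vertices of a
simplicial polytope can be perturbed into general position, part (i)
also contains the result of Larman and Mani on simplicial polytopes.

To pass from (i) to (ii) we show that any set of $n$ vertices has
affinely independent intersection with some face of codimension at
most $n/4$. If this face has dimension at least $n-1$, then the $n$
vertices can be moved along disjoint paths to affinely independent
positions in it. Thus $n-1+\lfloor n/4 \rfloor$ dimensions suffice,
which accounts for the denominator 5 in both theorems.

Section \ref{sec:pre} collects the facts on graphs and polytopes that
we use. Affinely independent sets are treated in Section
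\ref{sec:indep}, and the face just mentioned is constructed in Section
\ref{sec:face}. These two results are combined in Section
\ref{sec:proof}, where we also recall Gallivan's examples. Section
\ref{sec:cell} extends the bounds to Cohen-Macaulay polyhedral
complexes.

\begin{remark} {\rm
Several ingredients of the proof have precedents. Lifting the graph of
a vertex figure through two-dimensional faces is a standard way to
prove Gr\"unbaum's theorem. Moving the given vertices into a face (in
their case, a simplex) is the method of Werner and Wotzlaw \cite{WW}
for polytopes with few vertices. The relation between disjoint paths
and affine independence used in Section \ref{sec:indep} is in the
spirit of the convex embeddings of Linial, Lov\'asz and Wigderson
\cite{LLW}. Finally, the counting in Section \ref{sec:face} was guided
by a theorem of Alon, Mubayi and Thomas \cite{AMT} on induced forests;
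see Remark \ref{rem:forest}. \qed}
\end{remark}

\section{Preliminaries}
\label{sec:pre}

Graphs and directed graphs are finite. A path may consist of a single
node, and paths are \emph{disjoint} if they share no node. We write
$\gG \sm V$ for the subgraph of $\gG$ induced on the nodes outside
$V$. A \emph{model} of a graph $\hH$ in $\gG$ is a family $(B_u)$ of
pairwise disjoint nonempty sets of nodes of $\gG$, called \emph{branch
sets} and indexed by the nodes of $\hH$, such that each $B_u$ induces
a connected subgraph and some edge of $\gG$ joins $B_u$ to $B_w$
whenever $u$ and $w$ are adjacent in $\hH$. Thus $T$ roots a complete
minor if the complete graph on $T$ has a model with $t \in B_t$ for
all $t \in T$.

\begin{lemma}
Let $(B_u)$ be a model of $\hH$ in $\gG$, let $T$ be a set of nodes of
$\gG$ and let $\varphi$ be an injective map from $T$ to the node set
of $\hH$, with $t \in B_{\varphi(t)}$ for all $t \in T$. If
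$\varphi(T)$ roots a complete minor in $\hH$, then $T$ roots a
complete minor in $\gG$ in which the branch set of each $t$ contains
$B_{\varphi(t)}$.
\label{lem:compose}
\end{lemma}
\begin{proof}
As the branch set of $t$, take the union of the sets $B_u$, where $u$
runs through the branch set of $\varphi(t)$ in $\hH$.
\end{proof}

We will twice use the following standard combination of Menger's
theorem with matroid intersection. In both applications, independence
will mean linear or affine independence.

\begin{lemma}
Let $X$ and $Y$ be sets of nodes of a directed graph $\dD$ and let $r$
be the rank function of a matroid on $Y$. For a set $S$ of nodes, let
$R(S)$ be the set of elements of $Y$ which can be reached from $X$ by
a directed path having no node in $S$. Suppose that
\begin{equation}
|S| + r(R(S)) \, \ge \, |X|
\label{eq:menger}
\end{equation}
for every $S$. Then there are $|X|$ disjoint directed paths which
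start in $X$ and whose last nodes form an independent subset of $Y$.
\label{lem:menger}
\end{lemma}
\begin{proof}
Consider the subsets of $Y$ which occur as the set of last nodes of a
family of disjoint directed paths starting in $X$. These are the
independent sets of a second matroid on $Y$ \cite{Pe}; let $r'$ be its
rank function. By the matroid intersection theorem \cite{Ed}, the
largest size of a set which is independent in both matroids is the
minimum of $r'(A) + r(Y \sm A)$ over all $A \subseteq Y$. By Menger's
theorem, for each $A$ there is a set $S$ of $r'(A)$ nodes which meets
all directed paths from $X$ to $A$. Then $R(S) \subseteq Y \sm A$, so
$r'(A) + r(Y \sm A) \ge |X|$ by (\ref{eq:menger}).
\end{proof}

Our reference for convex polytopes is \cite{Zi}. We identify the
affine hull of a $d$-dimensional polytope $P$ with $\RR^d$ and count
$P$ among its own faces. When $d \ge 1$, we fix for each facet $F$ an
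affine function $h_F$ which vanishes on $F$ and is positive on
$P \sm F$. The following facts are standard.
\begin{itemize}
\itemsep=2pt
\item[(P1)] If a vertex $x$ does not lie in a face $E$, then some
facet contains $E$ but not $x$.

\item[(P2)] For each vertex $y$, the functions $h_F$ with $y \in F$
span the space of affine functions vanishing at $y$. Consequently, all
the $h_F$ together span the space of all affine functions.

\item[(P3)] If $g$ is an affine function and $x$ is a vertex such that
$g(y) \le g(x)$ for all neighbors $y$ of $x$ in $\gG(P)$, then $x$
maximizes $g$ on $P$.
\end{itemize}

Balinski's theorem is needed in the following form, for which see
\cite[Theorem 2.2]{At} and the proof in \cite[Section 3.5]{Zi}.

\begin{theorem}
{\rm (Balinski \cite{Ba})} If $V$ is a set of vertices of a
$d$-dimensional convex polytope $P$ and the affine hull of $V$ has
dimension at most $d-2$, then $\gG(P) \sm V$ is connected.
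\label{thm:ba}
\end{theorem}

\section{The affinely independent case}
\label{sec:indep}

This section is devoted to part (i) of Theorem \ref{thm:minor}.

\begin{proposition}
Every affinely independent set $T$ of vertices of a convex polytope
$P$ roots a complete minor in $\gG(P)$.
\label{prop:indep}
\end{proposition}
\begin{proof}
We use induction on the dimension of $P$. We may assume that
$|T| \ge 2$. Choose $v \in T$ and place the origin at $v$, so that
$X = T \sm \{v\}$ is linearly independent. Let $N$ be the set of
neighbors of $v$ in $\gG(P)$. Choose a linear functional $\ell$ which
is greater than 1 at all vertices of $P$ other than $v$, and consider
the vertex figure $Q = P \cap \{\ell = 1\}$. Its vertices are the
points $u/\ell(u)$ for $u \in N$, and we use this to identify the node
set of $\gG(Q)$ with $N$. Distinct $u, w \in N$ are adjacent in
$\gG(Q)$ if and only if $v, u, w$ lie in a two-dimensional face of
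$P$. A subset of $N$ is linearly independent if and only if the
corresponding vertices of $Q$ are affinely independent.

For a vertex $x \ne v$ of $P$, let $F_x$ be the smallest face of $P$
containing $v$ and $x$. Define a directed graph $\dD$ on the vertices
of $P$ other than $v$ by drawing an arc from $x$ to $y$ whenever
$x \notin N$ and $y$ is a neighbor of $x$ in $\gG(F_x)$. Note that
such a neighbor is never equal to $v$. This directed graph has two
evident properties:
\begin{itemize}
\itemsep=0pt
\item[{\rm (a)}] no arc starts in $N$, and
\item[{\rm (b)}] if there is a directed path from $x$ to $y$, then
$F_y \subseteq F_x$.
\end{itemize}

\medskip
\noindent {\bf Claim:} There are $|X|$ disjoint directed paths in
$\dD$ which start in $X$ and whose last nodes form a linearly
independent subset of $N$.

\medskip
We first derive the proposition from the claim. For $x \in X$, let
$\varphi(x)$ be the last node of the path starting at $x$. For
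$u \in N$, let $L_u$ be the node set of the path ending at $u$, if
there is one, and let $L_u = \{u\}$ otherwise. By (a), the sets $L_u$
are pairwise disjoint. We will enlarge them to a model of $\gG(Q)$ in
$\gG(P) \sm \{v\}$.

Consider an edge $uw$ of $Q$ and the corresponding two-dimensional
face $\Phi$ of $P$. Removing $v$ from the cycle $\gG(\Phi)$ leaves a
path $W$ from $u$ to $w$. Since $\Phi$ is a face, we have
$N \cap \Phi = \{u,w\}$. Hence every inner node $x$ of $W$ satisfies
$x \notin N$ and $F_x = \Phi$. In particular, the paths $W$ arising
from different edges of $Q$ have no inner node in common. Moreover, if
such a node $x$ lies in $L_z$ for some $z \in N$, then $z \in \Phi$ by
(b), so that $z \in \{u,w\}$. It follows that $W$ has a subpath from
$L_u$ to $L_w$ none of whose inner nodes lies in any of the sets
$L_z$. Assign these inner nodes to $u$. Having done this once for each
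edge of $Q$, let $B_u$ consist of $L_u$ and all nodes assigned to $u$.
Then $(B_u)_{u \in N}$ is a model of $\gG(Q)$ in $\gG(P) \sm \{v\}$,
and $x \in B_{\varphi(x)}$ for all $x \in X$.

The set $\varphi(X)$ corresponds to affinely independent vertices of
$Q$, so it roots a complete minor in $\gG(Q)$ by induction. By Lemma
\ref{lem:compose}, $X$ roots a complete minor in $\gG(P) \sm \{v\}$ in
which the branch set of each $x$ contains the neighbor $\varphi(x)$ of
$v$. Adding the branch set $\{v\}$, we see that $T$ roots a complete
minor in $\gG(P)$.

To prove the claim we apply Lemma \ref{lem:menger} to $Y=N$, with the
matroid of linear independence. Since $X$ is linearly independent,
(\ref{eq:menger}) will follow if we show that $X$ lies in the linear
span of $S \cup R(S)$ for every set $S$ of nodes of $\dD$. Suppose
that this fails for some $S$. Then there is a linear functional $f$
which vanishes on $S \cup R(S)$ and is positive at some $x_0 \in X$.
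Let $Z$ be the set of nodes which can be reached from $X$ by a
directed path having no node in $S$. Thus $x_0 \in Z$ and
$Z \cap N = R(S)$. Set
\[ \mu \, = \, \max_{z \in Z} \, \frac{f(z)}{\ell(z)} \, > \, 0,
\qquad g \, = \, f - \mu \ell. \]
The functional $g$ has maximum value zero on $Z$ and is negative on
$S \cup R(S)$. Among the nodes $x \in Z$ with $g(x) = 0$, choose one
for which $\ell(x)$ is smallest. We have $x \notin R(S)$ and hence
$x \notin N$. Therefore every neighbor $y$ of $x$ in $\gG(F_x)$ lies
in $Z \cup S$ and satisfies $g(y) \le 0$. By (P3), applied to $F_x$,
we have $g \le 0$ on $F_x$. The points of $F_x$ at which $g$ vanishes
thus form a face, which contains $v$ and $x$. By the definition of
$F_x$, this means that $g$ vanishes on all of $F_x$.

Since $\ell(v) < \ell(x)$, another application of (P3) gives a
neighbor $y$ of $x$ in $\gG(F_x)$ with $\ell(y) < \ell(x)$. From
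$g(y) = 0$ we get $y \notin S$ and so $y \in Z$. This contradicts the
choice of $x$ and proves the claim.
\end{proof}

\section{Removing affine dependences}
\label{sec:face}

We now bound the number of dimensions that must be given up in order
to destroy all affine dependences among a set of vertices.

\begin{proposition}
For every set $T$ of $n$ vertices of a convex polytope $P$, there is a
nonempty face $F$ of $P$ of codimension at most $n/4$ such that
$T \cap F$ is affinely independent.
\label{prop:face}
\end{proposition}

We need some terminology. A \emph{circuit} is a minimal affinely
dependent set of vertices of $P$. No three vertices are collinear, so
a circuit has at least four elements. For each circuit $C$ there are
nonzero real numbers $\alpha_x$, which we call its
\emph{coefficients}, such that
\begin{equation}
\sum_{x \in C} \, \alpha_x f(x) \, = \, 0
\label{eq:circuit}
\end{equation}
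for every affine function $f$. We write $\core(T)$ for the union of
the circuits contained in $T$. This set is empty if and only if $T$ is
affinely independent.

With $T$ fixed, the \emph{support} of an affine function is the set of
elements of $T$ at which it is nonzero. For instance, the support of
$h_F$ is $T \sm F$. For a face $F$ of $P$ we set
\[ K(F) \, = \, T \sm \core(T \cap F). \]
This set contains $T \sm F$, and it can only grow when $F$ is replaced
by one of its faces. The first of the following two rules is immediate
from (\ref{eq:circuit}), and the second follows from the first.
\begin{itemize}
\itemsep=2pt
\item[(S1)] A circuit contained in $T$ cannot meet a support in
exactly one element.

\item[(S2)] If at most one element of a support lies outside $K(F)$,
then the whole support is contained in $K(F)$.
\end{itemize}

\begin{lemma}
Suppose that $T = \core(T)$ and that the support of some affine
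function has exactly two elements. Then $|K(F)| \ge 4$ for some facet
$F$ of $P$.
\label{lem:pair}
\end{lemma}
\begin{proof}
Let $\{x,y\}$ be such a support. By (P1), some facet $F$ contains $y$
but not $x$. By (S1), the set $T \sm F$ has at least two elements, and
by (S2) we also have $y \in K(F)$. Hence $|K(F)| \ge 4$ unless
$T \sm F = \{x,z\}$ for some $z \notin \{x,y\}$.

In the latter case both $\{x,y\}$ and $\{x,z\}$ are supports. Choose a
circuit $C \subseteq T$ containing $x$. By (S1), it contains $y$ and
$z$ as well. Two of the coefficients $\alpha_x, \alpha_y, \alpha_z$
have the same sign. After changing all signs if necessary, we may
write $\{x,y,z\} = \{a,b,c\}$ with $\alpha_a, \alpha_b > 0$. Let $F'$
be a facet which contains $c$ but not $a$. Then $a \in K(F')$, and
(S2) gives $\{a,b,c\} \subseteq K(F')$. Equation (\ref{eq:circuit})
for $f = h_{F'}$ shows that $\alpha_e < 0$ for some $e \in C \sm F'$.
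This element of $K(F')$ differs from $a$, $b$ and $c$, so
$|K(F')| \ge 4$.
\end{proof}

\noindent \emph{Proof of Proposition \ref{prop:face}.} We use
induction on $n$, for all polytopes at once. For $n=0$ we take $F=P$.
The sets $T$ and $\core(T)$ contain the same circuits, so we may
assume that $T = \core(T) \ne \varnothing$.

\medskip
\noindent {\bf Claim:} For some $j \ge 1$ there is a nonempty face $E$
of $P$ of codimension $j$ with $|K(E)| \ge 4j$.

\medskip
For such a face, the set $\core(T \cap E)$ has at most $n-4j$
elements. By induction, $E$ has a nonempty face $F$, of codimension at
most $(n-4j)/4$ in $E$, whose intersection with $\core(T \cap E)$
contains no circuit. Then $T \cap F$ contains no circuit and $F$ has
codimension at most $n/4$ in $P$. So only the claim needs proof.

We may assume that $|K(F)| \le 3$ for every facet $F$, since otherwise
the claim holds with $j=1$. By (S1) and Lemma \ref{lem:pair}, every
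nonempty support then has at least three elements. Thus, for every
facet $F$ not containing $T$, the set $T \sm F$ has exactly three
elements and equals $K(F)$. We call these sets $T \sm F$
\emph{triples}. They have the following properties:
\begin{itemize}
\itemsep=0pt
\item[{\rm (a)}] two distinct triples share at most one element,
\item[{\rm (b)}] every element of $T$ lies in at least two triples,
and
\item[{\rm (c)}] two affine functions having the same triple as their
support are proportional on $T$.
\end{itemize}
Indeed, a triple which has two elements in $T \sm F = K(F)$ is
contained in this set by (S2), and (a) follows. By (P1), each
$x \in T$ lies in some triple $\{x,y,z\}$, and a facet containing $y$
but not $x$ gives a second one. This proves (b). If (c) failed, a
linear combination of the two functions would have a support with one
or two elements. The rest of the argument depends on the size of the
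circuits in $T$.

\medskip
{\bf Case 1:} Some circuit $C \subseteq T$ has four elements. Then $C$
is the vertex set of a convex quadrilateral. We label its elements
$x_1, x_2, x_3, x_4$ in cyclic order and read indices modulo 4. The
coefficients of $C$ alternate in sign, so by (\ref{eq:circuit}) every
triple containing $x_i$ contains $x_{i-1}$ or $x_{i+1}$. In view of
(a) and (b), there is exactly one triple $A_i$ containing $x_i$ and
$x_{i+1}$, the triples $A_{i-1}$ and $A_i$ are distinct, and no other
triple contains $x_i$. Using (a) again, we can write
\[ A_i \, = \, \{x_i, x_{i+1}, y_i\}, \qquad \text{where} \ \
y_i \notin C \ \ \text{and} \ \ y_i \ne y_{i+1}. \]
Choose facets $F_i$ with $T \sm F_i = A_i$.

We next show that $y_1 \ne y_3$. Suppose that $y_1 = y_3 = y$ and
choose $\lambda > 0$ so that $g = h_{F_1} - \lambda h_{F_3}$ vanishes
at $y$. Then $g(x_2) > 0 > g(x_3)$. By (P2), $g$ is a linear
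combination of functions $h_F$ with $y \in F$. The support of such a
function is neither $A_1$ nor $A_3$. Hence it either equals $A_2$ or
contains neither $x_2$ nor $x_3$. By (c), the vector
$(g(x_2), g(x_3))$ is therefore a multiple of
$(h_{F_2}(x_2), h_{F_2}(x_3))$. This is impossible, because both
entries of the latter vector are positive. Thus $y_1 \ne y_3$ and, by
symmetry, $y_2 \ne y_4$. The eight vertices $x_i, y_i$ are therefore
distinct.

Since $x_3 \in F_1 \sm F_3$, fact (P1) gives a facet $E$ of $F_1$
which contains $F_1 \cap F_3$ but not $x_3$. As
$x_3 \notin A_1 = K(F_1)$, some circuit in $T \cap F_1$ contains
$x_3$. In particular, $F_1$ has dimension at least two and $E$ is
nonempty. By (S1), applied within $F_1$, at least two elements of
$T \cap F_1$ lie outside $E$, and they all belong to $A_3$ by the
choice of $E$. Hence $A_3 \subseteq K(E)$ by (S2). We also have
$A_1 \subseteq K(E)$, so that $C \subseteq K(E)$. Applying (S2) to
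$A_2$ and $A_4$, we get $y_2, y_4 \in K(E)$. Thus $|K(E)| \ge 8$ and
the claim holds with $j=2$.

\medskip
{\bf Case 2:} Every circuit in $T$ has at least five elements. We
construct a chain $E_1 \supset E_2 \supset \cdots$ of nonempty faces,
where $E_j$ has codimension $j$, and write
\[ T_j \, = \, \core(T \cap E_j) \, = \, T \sm K(E_j). \]
Let $E_1$ be any facet not containing $T$, so that $|K(E_1)| = 3$.
Suppose that $E_j$ has been chosen and that some triple meets both
$T_j$ and $K(E_j)$. By (S2), this triple has exactly two elements in
$T_j$. Lemma \ref{lem:pair} therefore applies to the polytope $E_j$,
which has dimension at least two, and the set $T_j = \core(T_j)$. It
gives a facet $E_{j+1}$ of $E_j$ with $|T_j \sm T_{j+1}| \ge 4$; here
we use that $\core(T_j \cap E_{j+1}) = \core(T \cap E_{j+1})$.

The construction ends with a face $E_m$ such that every triple is
contained either in $T_m$ or in $K(E_m)$. By (b), some triple other
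than $K(E_1)$ meets $K(E_1)$, so $m \ge 2$. We will show that the set
$Z = T_{m-1} \sm T_m$ removed in the last step has at least five
elements.

Choose a circuit $C \subseteq T_{m-1}$ which meets $Z$, and note that
$C \cap Z = C \cap K(E_m)$. For every facet $F$ of $P$ we have
\[ \sum_{x \in C \cap Z} \, \alpha_x h_F(x) \, = \, 0. \]
Indeed, if the support of $h_F$ is contained in $T_m$, then every term
vanishes. Otherwise the support is contained in $K(E_m)$, and the sum
equals the one in (\ref{eq:circuit}). By (P2), the same identity holds
with any affine function in place of $h_F$, so $C \cap Z$ is affinely
dependent. Hence $C \subseteq Z$ and $|Z| \ge 5$. Altogether,
\[ |K(E_m)| \, \ge \, 3 + 4(m-2) + 5 \, = \, 4m, \]
and the claim holds with $j=m$. \qed

\begin{remark} {\rm
Let $P$ be a product of two simplices. A set of $n$ vertices of $P$ is
then the edge set of a bipartite graph, and it is affinely independent
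exactly when this graph is a forest. Passing to a face of codimension
$j$ amounts to deleting $j$ nodes. Proposition \ref{prop:face} thus
says that a bipartite graph with $n$ edges can be made acyclic by
deleting at most $n/4$ nodes. This special case is due to Alon, Mubayi
and Thomas \cite{AMT}, who proved it for all triangle-free graphs.
\qed}
\label{rem:forest}
\end{remark}

\section{Proof of Theorems \ref{thm:link} and \ref{thm:minor}}
\label{sec:proof}

The next lemma connects the results of the two previous sections.

\begin{lemma}
Let $T$ be a set of $n$ vertices of a $d$-dimensional convex polytope
$P$. If $P$ has a face $F$ of dimension at least $n-1$ such that
$T \cap F$ is affinely independent, then $T$ roots a complete minor in
$\gG(P)$.
\label{lem:push}
\end{lemma}
\begin{proof}
Let $\dD$ be the directed graph on the vertex set of $P$ with an arc
from $x$ to $y$ whenever $x \notin F$ and $y$ is a neighbor of $x$ in
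$\gG(P)$. We verify (\ref{eq:menger}) for $X=T$ and the vertex set $Y$
of $F$, with the matroid of affine independence. Let $S$ be a set of
vertices of $P$.

If $T \sm F \subseteq S$, then $T \sm S$ is contained in $T \cap F$.
It is thus an independent subset of $R(S)$, and
$|S| + r(R(S)) \ge |T \cap S| + |T \sm S| = n$.

Otherwise, choose $t \in T$ outside both $F$ and $S$, and suppose that
$|S| + r(R(S)) \le n-1$. The affine hull of $V = S \cup R(S)$ then has
dimension at most $n-2$. Since $F \ne P$, we have
\[ n-2 \, \le \, \dim (F) - 1 \, \le \, d-2. \]
Hence some vertex $w$ of $F$ is not in $V$ and, by Theorem
\ref{thm:ba}, there is a path from $t$ to $w$ in $\gG(P) \sm V$. Its
initial segment, up to the first vertex which lies in $F$, is a
directed path in $\dD$ avoiding $S$. That vertex therefore belongs to
$R(S) \subseteq V$, a contradiction.

Lemma \ref{lem:menger} now gives $n$ disjoint paths from $T$ to an
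affinely independent set $T'$ of vertices of $F$. Since no arc starts
in $F$, each path meets $F$ only in its last node. These paths,
together with the remaining vertices of $F$ as singletons, form a
model of $\gG(F)$ in $\gG(P)$. By Proposition \ref{prop:indep}, the
set $T'$ roots a complete minor in $\gG(F)$, and Lemma
\ref{lem:compose} finishes the proof.
\end{proof}

The upper bounds come from Gallivan's examples \cite{Ga}, which we
describe as in \cite{WW}. For $3m \le d+1$, let $P_{d,m}$ be the join
of $m$ quadrilaterals and $d+1-3m$ points. This polytope has dimension
$d$ and $d+1+m$ vertices. The quadrilaterals are pairwise disjoint
faces, so their diagonals form $2m$ disjoint pairs of nonadjacent
vertices. We will also use the fact that, for integers $n$,
\begin{equation}
n \, \le \, \frac{4d+7}{5} \quad \Longleftrightarrow \quad
n + \left\lfloor \frac{n}{4} \right\rfloor \, \le \, d+1.
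\label{eq:floor}
\end{equation}

\medskip
\noindent \emph{Proof of Theorem \ref{thm:minor}.} Part (i) is
Proposition \ref{prop:indep}. For part (ii), let $n = |T|$ and take a
face $F$ as in Proposition \ref{prop:face}. By (\ref{eq:floor}) we
have $\dim (F) \ge d - \lfloor n/4 \rfloor \ge n-1$, so Lemma
\ref{lem:push} applies.

To see that the bound is best possible, let $d \ge 2$ and set
$n = \lfloor (4d+7)/5 \rfloor + 1$ and $m = \lfloor n/4 \rfloor$. Then
$4 \le n \le d+2$ and
$1 \le m \le \lfloor (d+4)/5 \rfloor \le (d+1)/3$. Thus $P_{d,m}$ is
defined and has at least $n$ vertices. Let $T$ be a set of $n$ of its
vertices which includes those of the $m$ quadrilaterals. By
(\ref{eq:floor}) we have $n+m \ge d+2$, so at most $2m-1$ vertices lie
outside $T$. If $T$ rooted a complete minor, then for each of the $2m$
diagonals the branch set of one of its two ends would contain a vertex
outside $T$. Since branch sets are disjoint, this is impossible. \qed

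\medskip
\noindent \emph{Proof of Theorem \ref{thm:link}.} Let
$k = \lfloor (2d+3)/5 \rfloor$, so that $2k \le (4d+7)/5$. By
(\ref{eq:floor}), a $d$-dimensional polytope has at least $2k$
vertices. By Theorem \ref{thm:minor}, any distinct vertices
$s_1,\dots,s_k, t_1,\dots,t_k$ root a complete minor. For each $i$,
the union of the branch sets of $s_i$ and $t_i$ contains a path from
$s_i$ to $t_i$, and these $k$ paths are disjoint. Hence $k(d) \ge k$.

The reverse inequality is Gallivan's. It is clear for $d=1$. For
$d \ge 2$, let $k' = k+1$ and $m = \lfloor k'/2 \rfloor$. Again
$m \le \lfloor (d+4)/5 \rfloor \le (d+1)/3$. Since $5k' \ge 2d+4$, we
get $2k'+m \ge d+2$ from (\ref{eq:floor}), so $P_{d,m}$ has fewer than
$2k'+2m$ vertices. On the other hand, disjoint paths joining $k'$
pairs, among which are the $2m$ diagonals, use at least $2k'+2m$
vertices. So $\gG(P_{d,m})$ is not $k'$-linked. \qed

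\section{Cell complexes}
\label{sec:cell}

We close with the class of complexes considered in
\cite[Section 6]{At}. A finite regular cell complex $\cC$ has the
\emph{intersection property} if any two of its closed cells meet in a
closed cell, possibly the empty one. Such a complex is
\emph{Cohen-Macaulay} if its poset of cells is Cohen-Macaulay over
some field. We denote by $\gG(\cC)$ the graph formed by its vertices
and edges. The analogue of Balinski's theorem reads as follows; see
\cite[Theorem 6.1]{At}.

\begin{theorem}
{\rm (Fl{\o}ystad \cite{Fl})} If $\cC$ is a Cohen-Macaulay regular
cell complex of dimension $d$ with the intersection property, then
$\gG(\cC)$ is $d$-connected.
\label{thm:fl}
\end{theorem}

Our bounds carry over as soon as a single maximal cell is a polytope.
In particular, they hold for all Cohen-Macaulay polyhedral complexes
of dimension at least three.

\begin{proposition}
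Let $\cC$ be as in Theorem \ref{thm:fl}, with $d \ge 3$, and suppose
that some $d$-dimensional cell of $\cC$ has the face poset of a convex
polytope. Then every set of at most $\lfloor (4d+7)/5 \rfloor$
vertices of $\cC$ roots a complete minor in $\gG(\cC)$, and $\gG(\cC)$
is $\lfloor (2d+3)/5 \rfloor$-linked.
\label{prop:cell}
\end{proposition}
\begin{proof}
By assumption, $\gG(\cC)$ has a subgraph $\hH$ isomorphic to the graph
of a $d$-dimensional polytope. Let $T$ be a set of at most
$\lfloor (4d+7)/5 \rfloor$ vertices of $\cC$. Since $d \ge 3$, we have
$|T| \le d$. By Theorem \ref{thm:fl} and Menger's theorem, there are
$|T|$ disjoint paths from $T$ to $\hH$, each meeting $\hH$ only in its
last node. These last nodes root a complete minor in $\hH$ by Theorem
\ref{thm:minor}, so $T$ roots one in $\gG(\cC)$ by Lemma
\ref{lem:compose}. The assertion on linkedness follows as in the proof
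of Theorem \ref{thm:link}.
\end{proof}

The complexes of all faces of the polytopes $P_{d,m}$ show that both
bounds remain sharp in this setting. The arguments of Sections
\ref{sec:indep} and \ref{sec:face} depend on affine coordinates, and
we do not know the answer to the following question.

\begin{question}
Does Proposition \ref{prop:cell} hold without the assumption that some
$d$-dimensional cell has the face poset of a convex polytope?
\end{question}

\begin{thebibliography}{99}
%
\bibitem{AMT}
N.~Alon, D.~Mubayi and R.~Thomas,
\emph{Large induced forests in sparse graphs},
J. Graph Theory {\bf~38} (2001), 113--123.
%
\bibitem{At}
C.A.~Athanasiadis,
\emph{On the graph connectivity of skeleta of convex polytopes},
Discrete Comput. Geom. {\bf~42} (2009), 155--165; arXiv:0801.0939.
%
\bibitem{Ba}
M.L.~Balinski,
\emph{On the graph structure of convex polyhedra in $n$-space},
Pacific J. Math. {\bf~11} (1961), 431--434.
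%
\bibitem{BPU1}
H.T.~Bui, G.~Pineda-Villavicencio and J.~Ugon,
\emph{The linkedness of cubical polytopes: the cube},
Electron. J. Combin. {\bf~28} (2021), Paper P3.45.
%
\bibitem{BPU2}
H.T.~Bui, G.~Pineda-Villavicencio and J.~Ugon,
\emph{The linkedness of cubical polytopes: beyond the cube},
arXiv:2009.07071.
%
\bibitem{Ed}
J.~Edmonds,
\emph{Submodular functions, matroids, and certain polyhedra},
in \emph{Combinatorial Structures and their Applications} (Calgary,
1969), Gordon and Breach, New York, 1970, pp.~69--87.
%
\bibitem{FW}
R.~Fabila-Monroy and D.R.~Wood,
\emph{Rooted $K_4$-minors},
Electron. J. Combin. {\bf~20} (2013), no.~2, Paper P64.
%
\bibitem{Fl}
G.~Fl{\o}ystad,
\emph{Cohen-Macaulay cell complexes},
in \emph{Algebraic and Geometric Combinatorics}, Contemporary
Mathematics {\bf~423}, American Mathematical Society, Providence, RI,
2007, pp.~205--220.
%
\bibitem{Ga}
S.~Gallivan,
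\emph{Disjoint edge paths between given vertices of a convex
polytope},
J. Combin. Theory Ser. A {\bf~39} (1985), 112--115.
%
\bibitem{GLM}
S.~Gallivan, E.R.~Lockeberg and P.~McMullen,
\emph{Complete subgraphs of the graphs of convex polytopes},
Discrete Math. {\bf~34} (1981), 25--29.
%
\bibitem{Gr}
B.~Gr\"unbaum,
\emph{On the facial structure of convex polytopes},
Bull. Amer. Math. Soc. {\bf~71} (1965), 559--560.
%
\bibitem{Ka}
G.~Kalai,
\emph{Polytope skeletons and paths},
in \emph{Handbook of Discrete and Computational Geometry}, second
edition (J.E.~Goodman and J.~O'Rourke, eds.), Chapman \& Hall/CRC,
Boca Raton, FL, 2004, Chapter 20.
%
\bibitem{LM}
D.G.~Larman and P.~Mani,
\emph{On the existence of certain configurations within graphs and the
1-skeletons of polytopes},
Proc. London Math. Soc. (3) {\bf~20} (1970), 144--160.
%
\bibitem{LLW}
N.~Linial, L.~Lov\'asz and A.~Wigderson,
\emph{Rubber bands, convex embeddings and graph connectivity},
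Combinatorica {\bf~8} (1988), 91--102.
%
\bibitem{Pe}
H.~Perfect,
\emph{Applications of Menger's graph theorem},
J. Math. Anal. Appl. {\bf~22} (1968), 96--111.
%
\bibitem{PV}
G.~Pineda Villavicencio,
Polytopes and Graphs,
Cambridge University Press, Cambridge, 2024.
%
\bibitem{WW}
A.~Werner and R.F.~Wotzlaw,
\emph{On linkages in polytope graphs},
Adv. Geom. {\bf~11} (2011), 411--427; arXiv:0710.3726 (problem numbers
refer to the arXiv version).
%
\bibitem{Zi}
G.M.~Ziegler,
Lectures on Polytopes,
Graduate Texts in Mathematics {\bf~152}, Springer-Verlag, New York,
1995.
%
\end{thebibliography}
\end{document}
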